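\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cL}{{\cal L}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Failure of Carleson's theorem\\
for differential operators\\
with conical symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

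\noindent{\bf Mathematics Subject Classification}\ \
Primary 42B08\,; Secondary 35P10, 42B25, 43A80.

\begin{abstract}
We show that Carleson's theorem fails for the spectral expansions of some elliptic systems with constant coefficients on $\T^3$ and $\R^3$, which can be taken arbitrarily close to the Laplacian. It also fails for the Maxwell operator of every biaxial medium and for scalar sub-Laplacians on a class of nilpotent groups of step two. The obstruction is local: it is a conical crossing of the eigenvalues of a homogeneous symbol. In its presence the spectral sums of a generic continuous function diverge almost everywhere, faster than any prescribed rate $o((\log\lambda)^{1/4})$. The problem for the Euclidean Laplacian itself is not settled here.
\end{abstract}

\section{Introduction}

Carleson's theorem \cite{Ca} leads to two problems in several variables. The first is to bound the maximal modulation of an operator whose symbol is singular at a single frequency. This was done by Sj\"olin \cite{Sj}, by Pramanik and Terwilleger \cite{PT}, by Sawano \cite{Sa} for pseudo-differential operators with homogeneous symbols, and by Zorin-Kranich \cite{ZK} for general Calder\'on--Zygmund operators.

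The second problem is the one that motivates the first. Given a self-adjoint differential operator $P$, put
\[
E_\lambda:=\one_{[-\lambda,\lambda]}(P).
\]
Does $E_\lambda f$ converge almost everywhere for every $f\in L^2$? For $P=-\Delta$ on $\T^n$, $n\ge2$, this is the open problem of spherical summation (see \cite{As}). Fourier sums over the dilates of a polygon do converge \cite{Fe1}. The classical negative results concern $L^p$ with $p<2$ \cite{KST}, or unrestricted rectangular sums \cite{Fe2}, which do not form a spectral family. The Rademacher--Menshov theorem gives convergence along the integers when $\log(2+|P|)f\in L^2$; see \cite{Me,MMP,CDY} for versions with continuous $\lambda$.

We shall see that the answer is negative already for elliptic systems with constant coefficients. The following notion describes the obstruction.

\begin{definition}\label{def:conical}
Let $A$ be a smooth function on an open cone in $\R^n\setminus\{0\}$ with values in the Hermitian $N\times N$ matrices, positively homogeneous of degree $m>0$. We call $\xi_0$ a \emph{conical point} of $A$ if $A(\xi_0)$ has an eigenvalue $\mu\ne0$, with eigenprojection $\Pi$, such that the matrices
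\[
\Pi\,\partial_jA(\xi_0)\,\Pi,\qquad j=1,\dots,n,
\]
do not all commute.
\end{definition}

Let $X$ be a smooth $n$-dimensional manifold with a smooth positive density, for instance $\T^n$ or an open subset of $\R^n$. Let $\cB:=C_0(X;\C^N)\cap L^2(X;\C^N)$, with the norm $\|f\|_\infty+\|f\|_2$. Throughout, $\omega:\N\to(0,\infty)$ is a nondecreasing function with
\[
\omega(\lambda)=o\bigl((\log\lambda)^{1/4}\bigr)\qquad(\lambda\to\infty).
\]
The choice $\omega=1$ is allowed.

\begin{theorem}\label{thm:main}
Let $P$ be a self-adjoint operator in $L^2(X;\C^N)$ which acts on $C_c^\infty$ as a differential operator of order $m\ge1$ with smooth coefficients and principal symbol $A(x,\xi)$. Let $U\subset X$ be a measurable set such that $A(x,\cdot)$ has a conical point for each $x\in U$. Then every $f$ in a dense $G_\delta$ subset of $\cB$ satisfies
\begin{equation}\label{eq:div}
\limsup_{\N\ni\lambda\to\infty}\frac{|E_\lambda f(x)|}{\omega(\lambda)}=\infty
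\qquad\mbox{for almost every }x\in U.
\end{equation}
\end{theorem}

No ellipticity is assumed, and the boundary conditions are arbitrary.

\begin{corollary}\label{cor:examples}
Let $X$ be $\T^3$ or an open subset of $\R^3$. The conclusion of Theorem \ref{thm:main} holds with $U=X$ for every self-adjoint realization of the following operators.
\begin{enumerate}
\item The system
\[
-\Delta+t\,\partial_3\begin{pmatrix}\partial_1&\partial_2\\ \partial_2&-\partial_1\end{pmatrix},
\qquad t\in\R\setminus\{0\},
\]
which is elliptic for $|t|<2$.
\item The Maxwell operator $\operatorname{curl}\varepsilon(x)^{-1}\operatorname{curl}$, where $\varepsilon(x)$ is a smooth real positive definite matrix with three distinct eigenvalues for almost every $x$.
\item The operator of linear elasticity of a cubic crystal whose constants satisfy $c_{11}>c_{12}$, $c_{44}>0$, $c_{12}+c_{44}\ne0$ and $c_{11}-c_{12}\ne2c_{44}$.
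\end{enumerate}
\end{corollary}

The same obstruction occurs for scalar operators. Let $\G=\R^d\times\R^n$ be the group with the law
\[
(x,z)(x',z')=\Bigl(x+x',z+z'+\tfrac12[x,x']\Bigr),
\]
where $[\cdot,\cdot]:\R^d\times\R^d\to\R^n$ is bilinear and skew. Define the skew matrices $J_\tau$, $\tau\in\R^n$, by $J_\tau x\cdot x'=\tau\cdot[x,x']$. The sub-Laplacian of $\G$ is
\[
\Delta_\G:=\sum_{j=1}^d\Bigl(\partial_{x_j}+\tfrac12[x,e_j]\cdot\nabla_z\Bigr)^2 .
\]

\begin{theorem}\label{thm:group}
Suppose that $\tau\mapsto iJ_\tau$ has a conical point $\tau_0$ at which $J_{\tau_0}$ is invertible. Let $X=\Gamma\backslash\G$, where $\Gamma$ is a discrete subgroup, possibly trivial. Let $P$ be a self-adjoint realization of $-\Delta_\G$ on $X$. Then {\rm(\ref{eq:div})} holds with $U=X$ for every $f$ in a dense $G_\delta$ subset of $C_0(X)\cap L^2(X)$.
\end{theorem}

This applies to a group of dimension seven, and to the free groups of step two on $4,6,8,\dots$ generators. I know of no earlier example of a constant coefficient differential operator, or of a homogeneous sub-Laplacian, for which Carleson's theorem fails in $L^2$.

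Here is the idea. Near a conical point an eigenvalue of the symbol behaves like $\xi_3+(\xi_1^2+\xi_2^2)^{1/2}$. On the plane $\xi_3=-\xi_2$, near the positive $\xi_2$-axis, this is approximately $\xi_1^2/(2\xi_2)$. The region between two level curves of the last function contains arbitrarily large discs. Hence the pieces of a suitable polynomial can be made to enter the spectral sums in a prescribed order.

The polynomial is a tree system, of the kind used to construct divergent rearrangements \cite{NU,Ol}. The closest earlier work is that of Karagulyan \cite{Ka}, who placed such a system in sectors to prove that maximal directional Hilbert transforms are unbounded. Freezing coefficients at high frequency is also a known device; see \cite{KST}. The new point is that a conical crossing provides the room which the construction needs.

Section \ref{sec:prelim} fixes notation. Section \ref{sec:tree} constructs the polynomial and reduces the theorems to a finite statement. Section \ref{sec:cone} places the polynomial at a conical point. Theorem \ref{thm:main} and Corollary \ref{cor:examples} are proved in Section \ref{sec:proofs}, and Theorem \ref{thm:group} in Section \ref{sec:group}.

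\section{Preliminaries}\label{sec:prelim}

We use two parameters: a number $0<\delta<1/2$ and an integer $k$, which is taken large after everything else has been fixed. We put
\[
K:=8^{k^2}.
\]
The constants implied by $\lesssim$ and $O(\cdot)$ may depend on $\delta$, on the operator and on the conical point. They never depend on $k$ or on running indices. By $C_n$ we denote constants depending only on $n$.

\subsection{Notations on intervals}

\begin{definition}
\begin{enumerate}
\item For a dyadic interval $I\subset[1,2)$ of length $2^{-j}$, we write $j(I):=j$. Its center is $c(I)$, and its left and right halves are $I_-$ and $I_+$.
\item $\cT$ is the set of such intervals with $0\le j(I)<k$, and $\cL$ is the set of those with $j(I)=k$.
\end{enumerate}
\end{definition}

For $I\in\cT$ and $L\in\cL$ we have
\begin{equation}\label{eq:centers}
|c(I)-c(L)|\ge2^{-k-1}.
\end{equation}
If $L\subset I$, then $c(I)<c(L)$ exactly when $L\subset I_+$.

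\subsection{An auxiliary function}

Let $s(\theta)$ be the Fej\'er mean of degree $k^2$ of $\operatorname{sgn}(\cos\theta)$. It is real and $|s|\le1$. The Fourier coefficients of $\operatorname{sgn}(\cos\theta)$ have modulus $2/(\pi|l|)$ for odd $l$ and vanish for even $l$. Therefore
\begin{equation}\label{eq:s}
\int_0^{2\pi}(1-s^2)\frac{d\theta}{2\pi}\lesssim\frac{\log k}{k^2},
\qquad
m_0:=\int_0^{2\pi}\frac{1+s(\theta)}2\cos\theta\,\frac{d\theta}{2\pi}
=\frac{k^2}{\pi(k^2+1)}\ge\frac14.
\end{equation}

\subsection{Approximate eigenfunctions}

\begin{lemma}\label{lem:quasi}
Let $\varphi$ belong to the domain of $P$, and let $\kappa,\lambda>0$ be distinct. Then
\[
\|E_\lambda\varphi-\one_{\{\kappa<\lambda\}}\varphi\|_2
\le\frac{\|(P-\kappa)\varphi\|_2}{|\kappa-\lambda|}.
\]
\end{lemma}

\begin{proof}
The function $t\mapsto\one_{[-\lambda,\lambda]}(t)-\one_{\{\kappa<\lambda\}}$ has modulus at most $1$ and vanishes for $|t-\kappa|<|\kappa-\lambda|$. Apply the spectral theorem.
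\end{proof}

\section{A tree polynomial and a reduction of the theorems}\label{sec:tree}

\subsection{The tree polynomial}

\begin{definition}
Let $\theta=(\theta_I)_{I\in\cT}$ be real variables and let $\alpha:=\delta/\sqrt k$. Starting from $p_{[1,2)}:=1$ and $g_{[1,2)}:=0$, define for $I\in\cT$
\[
h_I:=1-|g_I|^2,\qquad
p_{I_\pm}:=p_I\,\frac{1\pm s(\theta_I)}2,\qquad
g_{I_\pm}:=g_I+\alpha h_Ie^{i\theta_I}.
\]
Then put
\[
F:=\alpha\sum_{I\in\cT}p_Ih_Ie^{i\theta_I},\qquad
F^L:=\alpha\sum_{I\in\cT\,:\,c(I)<c(L)}p_Ih_Ie^{i\theta_I}\quad(L\in\cL).
\]
\end{definition}

\begin{lemma}\label{lem:tree}
The following hold for large $k$.
\begin{enumerate}
\item $|F|\le1$.
\item The function $p_Ih_I$ takes values in $[0,1]$. It is a trigonometric polynomial in the variables $\theta_J$, $J\supsetneq I$, of degree at most $2^k$ in each.
\item Let $\phi_I$, $I\in\cT$, be any real numbers, and substitute $\theta_I=8^{kj(I)}y+\phi_I$. Then the set of $y\in\R/2\pi\Z$ for which
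\[
\max_{L\in\cL}|F^L|<\frac{\delta\sqrt k}8
\]
has normalized measure at most $192\,\delta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $t+\alpha(1-t^2)\le1$ for $0\le t\le1$, induction gives $|g_I|\le1$ and $0\le h_I\le1$. We also have $p_I\ge0$ and $\sum_{L\subset I}p_L=p_I$. Thus $F=\sum_Lp_Lg_L$ is a convex combination of numbers of modulus at most $1$, which proves (1).

By induction, $h_I$ has degree at most $2^{j(I)}\le2^{k-1}$ in each variable. The degree of $p_I$ is at most $k^2\le2^{k-1}$. This proves (2).

For (3), consider
\[
W:=\sum_{L\in\cL}p_L\,(\re F^L-\alpha km_0)^2 .
\]
Since $\alpha k=\delta\sqrt k$ and $m_0\ge1/4$, we have $W\ge(\alpha k/8)^2$ on the set in question. It is therefore enough to show that the mean of $W$ in $y$ is at most $3\delta^2\alpha^2k^2$.

Substitute instead $\theta_I=u_{j(I)}+\phi_I$, with $u=(u_0,\dots,u_{k-1})\in\T^k$. Then $W$ has degree at most $3\cdot2^k<8^k$ in each $u_j$. A relation $\sum_jl_j8^{kj}=0$ with integers $|l_j|<8^k$ is trivial. Hence the mean of $W$ in $y$ equals its mean over $\T^k$.

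Let $u$ be uniformly distributed. Given $u$, run a random path $[1,2)=I_0\supset\dots\supset I_k=L$ which passes from $I$ to $I_\pm$ with probability $(1\pm s(\theta_I))/2$. Its conditional probability of ending at $L$ is $p_L$. Write $\vartheta_j:=\theta_{I_j}$, and let $\epsilon_j$ be $1$ if $I_{j+1}=(I_j)_+$ and $0$ otherwise.

Both $I_j$ and $g_{I_j}$ are determined by $u_0,\dots,u_{j-1}$ and the first $j$ steps, and $\vartheta_j$ is uniform and independent of these data. Consequently the variables $\epsilon_j\cos\vartheta_j$ are independent with mean $m_0$, and
\[
\E|g_{I_j}|^2\le j\alpha^2\le\delta^2 .
\]

Let $L'$ be the end of a second path, conditionally independent of the first given $u$. If the paths agree up to step $j$, they separate at that step with probability $\int(1-s^2)\,d\theta/(4\pi)$. By (\ref{eq:s}), the probability that $L\ne L'$ is $O(k^{-1}\log k)$. Put
\[
Y(L,L'):=\alpha\sum_{I\supsetneq L',\ c(I)<c(L)}h_Ie^{i\theta_I}.
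\]
Then $|Y|\le\alpha k$ and $F^L=\sum_{L'}p_{L'}Y(L,L')$. Jensen's inequality gives
\begin{align*}
\E W&\le\E\bigl(\re Y(L,L')-\alpha km_0\bigr)^2\\
&\le\E\bigl(\re Y(L,L)-\alpha km_0\bigr)^2+O(\alpha^2k\log k).
\end{align*}
Finally,
\[
\re Y(L,L)-\alpha km_0
=\alpha\sum_{j=0}^{k-1}(\epsilon_j\cos\vartheta_j-m_0)
-\alpha\sum_{j=0}^{k-1}\epsilon_j|g_{I_j}|^2\cos\vartheta_j .
\]
The two terms have second moments at most $\alpha^2k$ and $\alpha^2k^2\delta^2$, respectively. Thus $\E W\le(2\delta^2+o(1))\alpha^2k^2$, as required.
\end{proof}

\subsection{Reduction to a finite statement}

\begin{lemma}\label{lem:reduction}
Let $U\subset X$ have finite measure. Suppose that there is a constant $C_0$ with the following property. For every $\gamma\in(0,1)$ there is $c>0$ such that, for all large $k$, one can find finitely many $f_i\in C_c(X;\C^N)$ satisfying
\[
\Bigl\|\sum_i|f_i|\Bigr\|_\infty+\Bigl\|\sum_i|f_i|\Bigr\|_2\le C_0
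\]
and
\begin{equation}\label{eq:finite}
\Bigl|\Bigl\{x\in U\,:\,\max_i\max_{\lambda\in\Lambda_k}|E_\lambda f_i(x)|<c\sqrt k\Bigr\}\Bigr|\le\gamma,
\end{equation}
where $\Lambda_k:=\N\cap[k,\exp(C_0k^2)]$. Then {\rm(\ref{eq:div})} holds for all $f$ in a dense $G_\delta$ subset of $\cB$.
\end{lemma}

\begin{proof}
For $j\in\N$ put
\begin{align*}
S_j(f)&:=\Bigl\{x\in U:\sup_{\N\ni\lambda\ge j}\frac{|E_\lambda f(x)|}{\omega(\lambda)}>j\Bigr\},\\
O_j&:=\{f\in\cB:|U\setminus S_j(f)|<1/j\}.
\end{align*}
The sets $S_j(f)$ decrease in $j$, so (\ref{eq:div}) holds for $f\in\bigcap_jO_j$. By Baire's theorem it suffices to prove that each $O_j$ is open and dense.

If $f\in O_j$, the defining inequality remains true when $\lambda$ is restricted to a suitable finite set and the level $j$ is slightly raised. Since $E_\lambda$ is bounded on $L^2$, Chebyshev's inequality shows that $O_j$ is open.

Let $f_0\in\cB$ and $t>0$. Choose $\gamma$ with $\gamma(1+|U|)<1/j$, and put
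\[
f:=f_0+t\sum_i\sigma_if_i,
\]
where the $\sigma_i$ are independent and uniform on the unit circle. Then $\|f-f_0\|_\cB\le C_0t$. For $a,b\in\C^N$ with $a\ne0$, the probability that $|\sigma_ia+b|\le\gamma|a|$ is at most $\gamma$.

Apply this at each $x$ outside the set in (\ref{eq:finite}), with an index $i$ attaining the maximum and the other phases fixed. By Fubini's theorem, some choice of the phases gives
\[
\max_{\lambda\in\Lambda_k}|E_\lambda f|>\gamma tc\sqrt k
\]
on $U$, outside a set of measure at most $\gamma(1+|U|)$. Since $\max_{\Lambda_k}\omega=o(\sqrt k)$, this $f$ lies in $O_j$ when $k$ is large.
\end{proof}

\section{Rearrangement at a conical point}\label{sec:cone}

In this section $A$, $\xi_0$, $\mu$ and $\Pi$ are as in Definition \ref{def:conical}. We prove the following.

\begin{proposition}\label{prop:cone}
There is a unit vector $v\in\C^N$ with the following property. For all large $k$ there are real numbers $t_L$, $L\in\cL$, and finitely many
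\[
(b_\nu,\zeta_\nu,\mu_\nu,v_\nu)\in\C\times\R^n\times\R\times\C^N
\]
such that the polynomials
\[
G(z):=\sum_\nu b_\nu e^{i\zeta_\nu\cdot z},\qquad
G^L(z):=\sum_{\nu\,:\,\mu_\nu<t_L}b_\nu e^{i\zeta_\nu\cdot z}
\]
satisfy the four conditions below.
\begin{enumerate}
\item $|G|\le1$ and $\sum_\nu|b_\nu|\le K^{2/3}$.
\item $|\zeta_\nu-\xi_0|+|v_\nu-v|+|\mu_\nu-\mu|+|t_L-\mu|\lesssim K^{-1}$.
\item $|(A(\zeta_\nu)-\mu_\nu)v_\nu|\lesssim K^{-12}$ and $|\mu_\nu-t_L|\ge K^{-11}$.
\item In every cube $Q\subset\R^n$ of side at least $K^{10}$,
\[
\max_{L\in\cL}|G^L|\ge\frac{\delta\sqrt k}8
\]
outside a set of measure at most $C_n\delta^2|Q|$.
\end{enumerate}
\end{proposition}

\subsection{The linearized symbol}

For $\eta\in\R^n$ put $A'(\eta):=\sum_j\eta_j\partial_jA(\xi_0)$. Let $B(\eta)$ be the restriction of $\Pi A'(\eta)$ to the range of $\Pi$. The next lemma is a local form of a theorem of Motzkin and Taussky \cite{MT}.

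\begin{lemma}\label{lem:pencil}
There are linearly independent vectors $e,e'\in\R^n$ and a unit vector $v$ in the range of $\Pi$ with the following property. If $\rho>0$ and $|a|/\rho$ is small, then $B(\rho e+ae')$ has a unit eigenvector $v+O(|a|/\rho)$ with eigenvalue
\[
\frac{a^2}\rho+O\Bigl(\frac{|a|^3}{\rho^2}\Bigr).
\]
\end{lemma}

\begin{proof}
Choose $e,e'$ such that $B(e)$ and $B':=B(e')$ do not commute. By Rellich's theorem \cite[Chapter II, \S6]{Kato}, the Hermitian family $B(e)+tB'$ has an orthonormal basis of eigenvectors $w_i(t)$, with eigenvalues $\beta_i(t)$, all real analytic in $t$. Differentiating the eigenvalue equation gives $\beta_i'=\langle B'w_i,w_i\rangle$ and
\[
\langle B'w_i,w_j\rangle=(\beta_i-\beta_j)\langle w_i',w_j\rangle\qquad(i\ne j).
\]
In particular the left side vanishes when $\beta_i=\beta_j$. A second differentiation gives
\[
\beta_i''=2\sum_{j\,:\,\beta_j\ne\beta_i}\frac{|\langle B'w_i,w_j\rangle|^2}{\beta_i-\beta_j}.
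\]

The matrix $B'$ is not diagonal in the basis $w_i(0)$. Among the indices $i$ whose row has a nonzero off-diagonal entry, choose one with $\beta_i(0)$ largest. Then $\beta_i''(0)>0$. Put $v:=w_i(0)$.

By Euler's identity $B(\xi_0)$ is the nonzero scalar $m\mu$. Subtracting multiples of $\xi_0$ from $e$ and $e'$, we can therefore arrange $\beta_i(0)=\beta_i'(0)=0$ without changing the eigenvectors. After rescaling $e'$ we have $\beta_i(t)=t^2+O(|t|^3)$. The new vectors $e,e'$ are independent, because $B(e)$ and $B(e')$ still do not commute. It remains to note that $B(\rho e+ae')=\rho\,(B(e)+(a/\rho)B(e'))$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cone}}

Put $\sigma:=K^{-10}$ and $a_j:=8^{kj}K$. For $I\in\cT$ with $j(I)=j$, let
\[
\eta_I:=\frac{a_j^2}{c(I)}\,e+a_je'.
\]
We define
\[
G(z):=e^{i\xi_0\cdot z}F\bigl((\sigma\eta_I\cdot z)_{I\in\cT}\bigr).
\]
Expand each $p_Ih_I$ into monomials, using Lemma \ref{lem:tree}(2). This writes $G$ as a sum of terms $b_\nu e^{i\zeta_\nu\cdot z}$ with $|b_\nu|\le1$. Here $\nu=(I,(l_J)_{J\supsetneq I})$ with integers $|l_J|\le2^k$, and
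\[
\zeta_\nu=\xi_0+\sigma\eta_\nu,\qquad\eta_\nu:=\eta_I+\sum_{J\supsetneq I}l_J\eta_J .
\]
There are at most $2^k(2^{k+1}+1)^k\le4^{k^2}=K^{2/3}$ terms. Together with Lemma \ref{lem:tree}(1), this proves (1).

Write $\eta_\nu=\rho e+ae'$ and $j=j(I)$. Since consecutive $a_j$ have ratio $8^k$,
\[
a=a_j\bigl(1+O(4^{-k})\bigr),\qquad
\rho=\frac{a_j^2}{c(I)}\bigl(1+O(4^{-k})\bigr).
\]
Since $K\le a_j\le K^2$, we get $|a|/\rho\lesssim K^{-1}$, $|a|^3/\rho^2\lesssim K^{-1}$ and $|\eta_\nu|\lesssim K^4$. By Lemma \ref{lem:pencil}, $B(\eta_\nu)$ has a unit eigenvector $w_\nu=v+O(K^{-1})$ with eigenvalue
\begin{equation}\label{eq:beta}
\beta_\nu=c(I)+O(4^{-k}).
\end{equation}

Let $R$ be the inverse of $A(\xi_0)-\mu$ on the kernel of $\Pi$, extended by zero on the range of $\Pi$. Set
\[
\mu_\nu:=\mu+\sigma\beta_\nu,\qquad
t_L:=\mu+\sigma c(L),\qquad
v_\nu:=w_\nu-\sigma RA'(\eta_\nu)w_\nu .
\]
Condition (2) is then clear. Taylor's formula gives
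\[
(A(\zeta_\nu)-\mu_\nu)v_\nu
=\sigma\bigl(\Pi A'(\eta_\nu)w_\nu-\beta_\nu w_\nu\bigr)+O(\sigma^2K^8)
=O(K^{-12}).
\]
By (\ref{eq:centers}) and (\ref{eq:beta}) we have $|\mu_\nu-t_L|\ge2^{-k-2}\sigma\ge K^{-11}$. This proves (3).

The same two formulas show that $\mu_\nu<t_L$ exactly when $c(I)<c(L)$. Hence
\[
G^L(z)=e^{i\xi_0\cdot z}F^L\bigl((\sigma\eta_I\cdot z)_{I\in\cT}\bigr).
\]
Choose $u\in\R^n$ with $e\cdot u=0$ and $e'\cdot u=1$. On a line $z+\R u$ we have
\[
\sigma\eta_I\cdot(z+tu)=8^{kj(I)}K^{-9}t+\sigma\eta_I\cdot z .
\]
By Lemma \ref{lem:tree}(3), the exceptional set in (4) meets this line in a set which has period $2\pi K^9$ in $t$ and density at most $192\,\delta^2$. The cube $Q$ lies in a cylinder with axis parallel to $u$, length at least $K^{10}$ and volume at most $C_n|Q|$. Fubini's theorem now gives (4). \qed

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:examples}}\label{sec:proofs}

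\subsection{Transplantation}

\begin{lemma}\label{lem:transplant}
Keep the notation of Proposition \ref{prop:cone}, and assume $\mu>0$. Let $S\ge K^{12}$ and $V>0$. Let $\Psi\in C_c(X;\C^N)$, and let $z$ be a continuous map from its support to $\R^n$. Suppose that functions $\varphi_\nu\in C_c^\infty(X;\C^N)$ satisfy
\begin{equation}\label{eq:approx}
\|\varphi_\nu-\Psi e^{i\zeta_\nu\cdot z}\|_2\lesssim K^{-1}V^{1/2},\qquad
\|(P-S\mu_\nu)\varphi_\nu\|_2\lesssim SK^{-12}V^{1/2}.
\end{equation}
Put $f:=\Psi\,G(z)$ and $\lambda_L:=\lceil St_L\rceil$. Then, for large $k$,
\[
\max_{L\in\cL}|E_{\lambda_L}f-\Psi\,G^L(z)|\le1
\]
outside a set of measure $O(K^{-1/2}V)$.
\end{lemma}

\begin{proof}
We have $|S\mu_\nu-\lambda_L|\ge SK^{-11}/2$, and $S\mu_\nu<\lambda_L$ exactly when $\mu_\nu<t_L$. Lemma \ref{lem:quasi} and (\ref{eq:approx}) give
\[
\bigl\|(E_{\lambda_L}-\one_{\{\mu_\nu<t_L\}})(\Psi e^{i\zeta_\nu\cdot z})\bigr\|_2\lesssim K^{-1}V^{1/2}.
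\]
Multiplying by $b_\nu$ and summing, we obtain
\[
\|E_{\lambda_L}f-\Psi G^L(z)\|_2^2\lesssim K^{-2/3}V.
\]
Apply Chebyshev's inequality and sum over the $2^k\le K^{1/6}$ intervals $L$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

A countable intersection of dense $G_\delta$ sets is again such a set. We may thus assume that $U$ has a compact neighborhood $U'$ inside a coordinate chart. On $U'$ the given density is comparable to Lebesgue measure, and we work in the coordinates.

Fix $\delta$ and $x_0\in U$. Apply Proposition \ref{prop:cone} to $A(x_0,\cdot)$. We may assume $\mu>0$, since replacing $P$ by $-P$ does not change $E_\lambda$. Put
\[
r:=K^{-13},\qquad\rho:=K^{26},
\]
and let $Q$ be any cube of side $r$ containing $x_0$. Choose a smooth function $0\le\chi\le1$ supported in the interior of $Q$, with $|\partial^\beta\chi|\lesssim r^{-|\beta|}$ for $|\beta|\le m$, and equal to $1$ on $Q$ outside a set of measure $\delta^2|Q|$. Put
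\[
\varphi_\nu(x):=\chi(x)e^{i\rho\zeta_\nu\cdot x}v_\nu .
\]
By the Leibniz rule and the smoothness of the coefficients,
\[
\rho^{-m}P\varphi_\nu
=\chi e^{i\rho\zeta_\nu\cdot x}A(x_0,\zeta_\nu)v_\nu+O\bigl(r+(\rho r)^{-1}\bigr)\one_Q
=\mu_\nu\varphi_\nu+O(K^{-12})\one_Q .
\]
Thus (\ref{eq:approx}) holds with $\Psi=\chi v$, $z(x)=\rho x$, $S=\rho^m$ and $V=|Q|$.

The function $f_Q(x):=\chi(x)G(\rho x)v$ is bounded by $1$, and the cube $\rho Q$ has side $K^{13}$. Combine Lemma \ref{lem:transplant} with Proposition \ref{prop:cone}(4). We obtain a number $k(x_0,\delta)$ such that, for $k\ge k(x_0,\delta)$ and every such cube $Q$,
\begin{equation}\label{eq:local}
\max\bigl\{|E_\lambda f_Q|:\lambda\in\N,\ k\le\lambda\le K^{26m+1}\bigr\}\ge\frac{\delta\sqrt k}9
\end{equation}
on $Q$, outside a set of measure at most $C_n\delta^2|Q|$.

The sets $U_k:=\{x_0\in U:k(x_0,\delta)\le k\}$ increase to $U$, so their outer measures tend to $|U|$. Partition $\R^n$ into cubes of side $K^{-13}$, and keep those which meet $U_k$. For large $k$ they lie in $U'$, and they cover $U$ up to a set of measure $o(1)$.

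For each of these cubes construct $f_Q$, using a point $x_0\in Q\cap U_k$. Then $\sum_Q|f_Q|\le\one_{U'}$, and the exceptional sets in (\ref{eq:local}) have total measure at most $C_n\delta^2|U'|$. Since $\delta$ is arbitrary and $\log K=k^2\log8$, Lemma \ref{lem:reduction} applies. \qed

\subsection{Proof of Corollary \ref{cor:examples}}

In each case we exhibit a conical point.

(1) The symbol is
\[
A(\xi)=|\xi|^2-t\,\xi_3\begin{pmatrix}\xi_1&\xi_2\\ \xi_2&-\xi_1\end{pmatrix}.
\]
At $\xi_0=(0,0,1)$ it is the identity. The matrices $\partial_1A(\xi_0)$ and $\partial_2A(\xi_0)$ are invertible and anticommute, so they do not commute.

(2) Fix $x$ at which $\varepsilon^{-1}$ has eigenvalues $\beta_1<\beta_2<\beta_3$. In its principal axes put
\[
u_\pm:=\Bigl(\pm\sqrt{(\beta_2-\beta_1)/2},\ 0,\ \sqrt{(\beta_3-\beta_2)/2}\Bigr).
\]
These vectors are independent, and $\varepsilon^{-1}=\beta_2+u_+u_-^T+u_-u_+^T$. Hence
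\[
A(\xi)=\beta_2(|\xi|^2-\xi\xi^T)+(u_+\times\xi)(u_-\times\xi)^T+(u_-\times\xi)(u_+\times\xi)^T .
\]
At $\xi_0=u_+$, the eigenvalue $\mu=\beta_2|u_+|^2$ has eigenspace $u_+^\perp$. On this plane $B(\eta)$ is a scalar plus $yw^T+wy^T$, where $w:=u_-\times u_+\ne0$ and $y:=u_+\times\eta$. The vector $y$ ranges over the whole plane. The matrices obtained for $y=w$ and for $0\ne y\perp w$ do not commute.

(3) With $\kappa:=c_{11}-c_{12}-2c_{44}\ne0$, the symbol is
\[
A(\xi)=c_{44}|\xi|^2+(c_{12}+c_{44})\xi\xi^T+\kappa\operatorname{diag}(\xi_1^2,\xi_2^2,\xi_3^2).
\]
At $\xi_0=(1,1,1)$, the eigenvalue $\mu=c_{11}-c_{12}+c_{44}>0$ has eigenspace $\xi_0^\perp$. For the standard basis vectors $e_j$,
\[
B(e_j)=2c_{44}+2\kappa\,(\Pi e_j)(\Pi e_j)^T .
\]
The vectors $\Pi e_1$ and $\Pi e_2$ are neither parallel nor orthogonal. So $B(e_1)$ and $B(e_2)$ do not commute. \qed

\section{Extension to sub-Laplacians}\label{sec:group}

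Finally we prove Theorem \ref{thm:group}. The scalar operator $-\Delta_\G$ contains a matrix symbol, which acts on linear functions times a Gaussian.

\begin{lemma}\label{lem:hidden}
On the cone where $J_\tau$ is invertible, put $|J_\tau|:=(J_\tau^TJ_\tau)^{1/2}$ and
\[
A(\tau):=\tfrac12\tr|J_\tau|+|J_\tau|+iJ_\tau,\qquad
\gamma_\tau(x):=\exp\bigl(-\tfrac14|J_\tau|x\cdot x\bigr).
\]
Then, for $w\in\C^d$,
\begin{equation}\label{eq:hidden}
-\Delta_\G\bigl[(w\cdot x)\gamma_\tau(x)e^{i\tau\cdot z}\bigr]
=(A(\tau)w\cdot x)\gamma_\tau(x)e^{i\tau\cdot z}.
\end{equation}
Under the hypothesis of Theorem \ref{thm:group}, $A$ has a conical point with $\mu>0$.
\end{lemma}

\begin{proof}
On functions $\psi(x)e^{i\tau\cdot z}$ the operator $-\Delta_\G$ acts as
\[
-\Delta_x+\tfrac14|J_\tau x|^2-iJ_\tau x\cdot\nabla_x .
\]
We have $\nabla\gamma_\tau=-\frac12|J_\tau|x\,\gamma_\tau$, and $J_\tau x\cdot|J_\tau|x=0$. Hence $\gamma_\tau$ is an eigenfunction of this operator with eigenvalue $\frac12\tr|J_\tau|$. The terms in which a derivative falls on $w\cdot x$ contribute $(|J_\tau|w\cdot x)\gamma_\tau$ and $(iJ_\tau w\cdot x)\gamma_\tau$. This proves (\ref{eq:hidden}).

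The symbol $A$ is smooth, Hermitian and homogeneous of degree $1$. Let $\beta$ be the eigenvalue of $iJ_{\tau_0}$ given by the hypothesis, and let $\Pi$ be its eigenprojection. Replacing $\tau_0$ by $-\tau_0$ if necessary, we have $\beta>0$. Then $\Pi$ is also the eigenprojection of $A(\tau_0)$ for the eigenvalue $\mu=\frac12\tr|J_{\tau_0}|+2\beta$.

Write $|J_\tau|+iJ_\tau=2iJ_\tau\Pi_+(\tau)$, where $\Pi_+$ is the positive spectral projection of $iJ_\tau$. Since $\Pi_+(\partial_j\Pi_+)\Pi_+=0$, the matrix $\Pi\,\partial_jA(\tau_0)\Pi$ differs from $2\Pi\,\partial_j(iJ_\tau)\Pi$ by a multiple of $\Pi$. These matrices therefore do not all commute.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:group}]
It suffices to treat a measurable set $U$ having a compact neighborhood $U'$ which lifts injectively to $\G$. We identify $U'$ with its lift. Apply Proposition \ref{prop:cone} to the symbol of Lemma \ref{lem:hidden} at its conical point $\tau_0$, and put
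\[
\psi(x):=(v\cdot x)\gamma_{\tau_0}(x),\qquad
\psi_\nu(x):=(v_\nu\cdot x)\gamma_{\zeta_\nu}(x).
\]
These functions and their derivatives have uniform Gaussian decay, and $\|\psi_\nu-\psi\|_2\lesssim K^{-1}$.

Let $Q:=[0,K^{13})^n$. Choose a cutoff $\chi(z)$ for $Q$ as in Section \ref{sec:proofs}, now with $r=K^{13}$. Fix $\chi_1\in C_c^\infty(\R^d)$ with $0\le\chi_1\le1$ and $\chi_1=1$ near the origin. Put
\[
\Psi:=\chi_1(x/K)\psi(x)\chi(z),\qquad
\varphi_\nu:=\chi_1(x/K)\psi_\nu(x)\chi(z)e^{i\zeta_\nu\cdot z}.
\]
A horizontal derivative falling on $\chi$ gives a factor $O(|x|K^{-13})$. The terms in which $\chi_1$ is differentiated are smaller than any power of $K^{-1}$. Hence (\ref{eq:hidden}) and Proposition \ref{prop:cone} give
\begin{equation}\label{eq:gro}
\begin{split}
\|\varphi_\nu-\Psi e^{i\zeta_\nu\cdot z}\|_2&\lesssim K^{-1}|Q|^{1/2},\\
\|(-\Delta_\G-\mu_\nu)\varphi_\nu\|_2&\lesssim K^{-12}|Q|^{1/2}.
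\end{split}
\end{equation}

Let $D(x,z):=(K^{-7}x,K^{-14}z)$, which is an automorphism of $\G$. For $(a,b)\in\Z^d\times K^{13}\Z^n$ define
\[
\Phi_{a,b}(x,z):=D\bigl((a,b)(x,z)\bigr),\qquad
T_{a,b}:=\Phi_{a,b}\bigl([0,1)^d\times Q\bigr).
\]
The sets $T_{a,b}$ partition $\G$. For those which meet $U$, put
\[
f_{a,b}:=\bigl(\Psi\,G(z)\bigr)\circ\Phi_{a,b}^{-1}.
\]
The set $D(\{|x|\lesssim K\}\times Q)$ shrinks to the identity as $k\to\infty$. So for large $k$ these functions, and the functions $\varphi_\nu\circ\Phi_{a,b}^{-1}$, are supported in $U'$. At a given point and for a given $a$, at most one $f_{a,b}$ is nonzero. Therefore
\[
\sum_{a,b}|f_{a,b}|\le\Bigl(\sup_x\sum_{a\in\Z^d}|\psi(x-a)|\Bigr)\one_{U'},
\]
and the constant is independent of $\delta$ and $k$.

Composition with $\Phi_{a,b}^{-1}$ multiplies all $L^2$ norms by the same constant, and
\[
\Delta_\G(\varphi\circ\Phi_{a,b}^{-1})=K^{14}(\Delta_\G\varphi)\circ\Phi_{a,b}^{-1}.
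\]
Thus (\ref{eq:gro}) becomes (\ref{eq:approx}) with $S=K^{14}$ and $V=|T_{a,b}|$. Lemma \ref{lem:transplant} applies to these scalar functions, since its proof does not involve the vectors $v_\nu$ or the dimension of $X$.

The function $\psi$ vanishes only on a proper subspace. So there is $c_\delta>0$ such that $|\psi|\ge c_\delta$ on $[0,1)^d$ outside a set of measure $\delta^2$. By Lemma \ref{lem:transplant} and Proposition \ref{prop:cone}(4), for large $k$ we have
\[
\max\bigl\{|E_\lambda f_{a,b}|:\lambda\in\N,\ k\le\lambda\le K^{15}\bigr\}\ge\frac{c_\delta\,\delta\sqrt k}9
\]
on $T_{a,b}$, outside a set of measure at most $C_n\delta^2|T_{a,b}|$. Lemma \ref{lem:reduction} completes the proof.
\end{proof}

\begin{remark}
\begin{enumerate}
\item To obtain the examples mentioned in the introduction, let $\tau$ range over the real symmetric $l\times l$ matrices, $l\ge2$, and put
\[
J_\tau=\begin{pmatrix}0&-\tau\\ \tau&0\end{pmatrix}.
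\]
A fixed unitary matrix transforms $iJ_\tau$ into $\tau\oplus(-\tau)$, so the identity matrix is a conical point. For $l=2$ the group has dimension $4+3=7$. For the free group of step two on $2l$ generators, $J_\tau$ ranges over all real skew matrices, and the same point is conical.

\item A small logarithmic regularity does not restore convergence. Take $\omega(\lambda)=\log^\theta(2+\lambda)$ with $0<\theta<1/4$, and let $f$ satisfy (\ref{eq:div}). Put
\[
g:=\sum_{\lambda\ge1}\omega(\lambda)^{-1}(E_\lambda-E_{\lambda-1})f .
\]
Then $\log^\theta(2+|P|)g\in L^2$. If $E_\lambda g(x)$ were bounded, summation by parts would give $E_\lambda f(x)=O(\omega(\lambda))$. So $E_\lambda g$ is unbounded almost everywhere on $U$. The critical exponent lies between $1/4$ and $1$, and we have not determined it.

\item Scalar symbols have no conical points. By Euler's identity, neither have symbols in two variables. Our theorems therefore say nothing about the Euclidean Laplacian, about systems in the plane, or about the Heisenberg groups.
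\end{enumerate}
\end{remark}

\end{document}
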